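\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\title{Irrationality of moduli of vector bundles over the Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\hcf}{hcf}
\DeclareMathOperator{\dlog}{dlog}
\newcommand{\moduli}[2]{\mathfrak{M}_{#1,#2}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dd}{\mathrm{d}}
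\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Xc}{\widetilde{X}}
\begin{document} \maketitle

\section{Introduction}\label{sec:intro}

Let $C$ be any smooth projective curve of genus $g\geq 2$ over $k=\mathbb{C}$, with Jacobian $J$. We write $\moduli{r}{d}$ for the variety parametrising stable bundles on $C$ of rank $r$ and degree $d$, and we put $h=\hcf(r,d)$. King and Schofield \cite{KS} proved that $\moduli{r}{d}$ is birational to the product of $\moduli{h}{0}$ with an affine space. For $h=1$ this determines the function field: it is purely transcendental over $k(J)$. For $h>1$ it leaves open whether $\moduli{h}{0}$ is really a new birational type, or whether a better argument would carry the reduction all the way down to $J$.

We show that it is new, for every curve whose genus is large compared with the least prime factor of $h$.

\begin{theorem}\label{thm:1}
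Suppose that $r$ and $d$ are both divisible by a prime $p$ and that $g\geq 2p+2$. Then $\moduli{r}{d}$ is not stably birational to $J$. More generally, it is not stably birational to any $\moduli{r'}{d'}$ for which $p$ does not divide $\hcf(r',d')$.
\end{theorem}

Here two varieties are \emph{stably birational} if they become birational after multiplication by projective spaces. No generality is asked of the curve, which may be hyperelliptic or defined over a number field, and the bound does not grow with the rank. For example, on every curve of genus at least $6$ the theorem applies to all even ranks and even degrees at once, and the two moduli spaces of rank $2$ are not stably birational to each other. Together with \cite{KS} it gives the following.

\begin{theorem}\label{thm:2}
If $g\geq 2r+2$, then $\moduli{r}{d}$ is birational to $J\times\mathbb{A}^{(r^2-1)(g-1)}$ if and only if $r$ and $d$ are coprime.
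\end{theorem}

Both theorems come from a statement about zero-cycles on the generic fibre of $\det\colon\moduli{r}{d}\to J$, which is the moduli space $\moduli{r}{L}$ of bundles whose determinant is the generic line bundle $L$ of degree $d$. For a smooth projective variety, $A_0$ denotes the group of zero-cycles of degree $0$ modulo rational equivalence.

\begin{theorem}\label{thm:3}
Let $\Xc$ be a smooth projective model over $k(J)$ of the generic fibre of $\det\colon\moduli{r}{d}\to J$. For every extension $F$ of $k(J)$, the group $A_0(\Xc_F)$ is killed by $h$. If $p$ is a prime dividing $h$ and $g\geq 2p+2$, then for some $F$ it contains an element of order $p$. In that case $\Xc$ is neither stably rational nor retract rational over $k(J)$.
\end{theorem}

In the coprime case $\moduli{r}{L}$ is rational, by \cite{KS} after earlier work of Newstead \cite{New}, and Hoffmann \cite{Hof} showed that this remains true over any field over which the curve has a point. Thus Theorem~\ref{thm:3} shows that coprimality cannot be dropped from that result. Some restriction on the genus is needed, because in genus $2$ the space $\moduli{2}{0}$ is birational to $J\times\PP^3$ (\cite{NR}). We do not claim that our bound is the best one, and we do not distinguish between different positive powers of $p$ in $h$. Nor do we decide whether $\moduli{r}{L}$ is rational for a complex point $L$ of $J$, since our obstruction vanishes over an algebraically closed field.

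The most familiar invariant is of no help in that last problem, since a resolution of the complex moduli space with fixed determinant has trivial Brauer group (\cite{Nit}, \cite{BHH}; see also \cite{BPT}). We use instead the ramified Brauer class $\psi$ on which the induction in \cite{KS} is built, and we evaluate it in a quotient of the Brauer group in which its ramification cannot be seen. This is in the spirit of Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. The quotient is detected by differential forms on the residue field of a $p$-adic valuation, through the symbol of Bloch and Kato \cite{BK}, which Bloch and Esnault \cite{BE} also applied to complex varieties. The use of forms in characteristic $p$ against rationality is due to Koll\'ar \cite{Kol} and, for zero-cycles, to Totaro \cite{Tot}; see \cite{FL} for a recent development. Those arguments find forms on a reduction of the variety. Ours lie on the ground field, so that we need no model of the moduli space, and this is why every curve can be treated.

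In section~\ref{sec:norm}, we show that the ramification of $\psi$ is restricted by the determinant: it must be a norm from the cyclic extension defined by any residue. In section~\ref{sec:forms}, we define a homomorphism on the $p$-torsion of the Brauer group of a suitable valued field and give a criterion for it to vanish on a corestriction. In section~\ref{sec:generic}, we construct a point of $J$ for which the norm condition implies this criterion; the genus enters only here. The last section combines these results to produce the zero-cycle.

\section{The norm condition}\label{sec:norm}

All fields of characteristic zero in this paper contain $k$, and we use the roots of unity in $k$ to identify $\mu_m$ with $\ZZ/m$. We fix a point $c\in C(k)$ and use it to identify each $\Pic^d(C)$ with $J$. For a finite extension $E'/E$, the norm $N_{E'/E}\colon J(E')\to J(E)$ takes a point to the sum of its conjugates. If $x\in J(F)$, we write $X_x$ for the fibre of $\det\colon\moduli{r}{d}\to J$ over $x$. It is a smooth, geometrically irreducible variety over $F$. We refer to \cite{GS} for Brauer groups, residues and Milnor $K$-theory.

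The stack of stable bundles is a $\mathbb{G}_m$-gerbe over $\moduli{r}{d}$, and we let $\psi\in\Br(\moduli{r}{d})$ be its class (cf.\ \cite{Hof}). Concretely, a point $e\in\moduli{r}{d}(E)$ is given by a stable bundle over a Galois extension of $E$, with isomorphisms between its conjugates which satisfy the descent condition up to a scalar $2$-cocycle of class $\psi(e)$. Sheaves carrying such data for a fixed cocycle of class $A$ will be called \emph{$A$-twisted}. The sheaf of homomorphisms between two $A$-twisted sheaves is an ordinary sheaf defined over $E$. The dimensions of $A$-twisted vector spaces are exactly the multiples of the index of $A$.

\begin{lemma}\label{lem:det}
Let $e\in\moduli{r}{d}(E)$. Then
\begin{enumerate}
\item[(i)] the index of $\psi(e)$ divides $h$,
\item[(ii)] there are finite extensions $E_i/E$ which split $\psi(e)$ and points $\xi_i\in J(E_i)$ such that $\det e=\sum_i N_{E_i/E}\,\xi_i$.
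\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cE$ be the twisted bundle given by $e$ and let $m$ be large. The fibre $\cE_c$ and the space $H^0(\cE(mc))$ are twisted vector spaces, of dimensions $r$ and $d+r(m+1-g)$. This gives (i).

The bundle $\mathcal{H}om(\cE_c\otimes\cO(-mc),\cE)$ is defined over $E$ and has a section which is an isomorphism at $c$. The cokernel of this map is a twisted torsion sheaf. Its length $n_y$ at a closed point $y$ of $C_E$ is a sum of dimensions of twisted vector spaces over $E(y)$, so it is a multiple of the index $i_y$ of $\psi(e)$ over $E(y)$. Choose a splitting field $E_y$ of degree $i_y$ over $E(y)$. Then
$$\det e=\sum_y n_y\,N_{E(y)/E}[y-c]=\sum_y N_{E_y/E}\bigl((n_y/i_y)[y-c]\bigr),$$
which is (ii).
\end{proof}

Applying (i) at the generic point, we see that $h\psi=0$. From (ii) we obtain the restriction on residues.

\begin{proposition}\label{prop:residue}
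Let $x\in J(F)$, let $\Gamma$ be a smooth curve over $F$ and let $e\in X_x(F(\Gamma))$. Let $P$ be a closed point of $\Gamma$ with residue field $F'$, let $\chi\in H^1(F',\mathbb{Q}/\ZZ)$ be the residue of $\psi(e)$ at $P$, and let $K/F'$ be the cyclic extension defined by $\chi$. Then $x\in N_{K/F'}J(K)$.
\end{proposition}

\begin{proof}
Let $E$ be the completion of $F(\Gamma)$ at $P$, and write $x=\sum N_{E_i/E}\,\xi_i$ as in Lemma~\ref{lem:det}. Let $F_i$ be the residue field of $E_i$ and $e_i$ its ramification index over $E$. Since $J$ is proper, $\xi_i$ specialises to a point $\xi_i^0\in J(F_i)$, and specialising the sum of the conjugates gives
$$x=\sum_i e_i\,N_{F_i/F'}\,\xi_i^0 \quad\text{in } J(F').$$
The residue of $\psi(e)$ over $E_i$ is $e_i\chi|_{F_i}$, and this is zero because $E_i$ is a splitting field. Hence $e_i$ is a multiple of $m_i=[KF_i:F_i]$. The $i$th term is therefore the norm from $KF_i$ of $(e_i/m_i)\xi_i^0$, and so it is a norm from $K$.
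\end{proof}

\section{Brauer classes and differential forms}\label{sec:forms}

Fix a prime $p$ and an isomorphism of fields $k\cong\mathbb{C}_p$. This makes $k$ a complete valued field with algebraically closed residue field of characteristic $p$. For a valued field $F$ extending $k$, we write $\cO_F$ for the valuation ring and $\bar F$ for the residue field, and a bar will always denote reduction. Differentials of $F$, $\cO_F$ and $\bar F$ are taken relative to $k$, $\cO_k$ and $\bar k$ respectively.

\begin{definition}
A \emph{Gauss field} is a finite extension $F$ of the henselisation of a rational function field $k(t_1,\dots,t_m)$ with its Gauss valuation. Elements $w_1,\dots,w_m\in\cO_F$ are \emph{coordinates} on $F$ if $\dd\bar w_1,\dots,\dd\bar w_m$ is a basis of $\Omega^1_{\bar F}$.
\end{definition}

Since $|k^*|$ is divisible, a Gauss field satisfies $F^*=k^*\cO_F^*$. Its residue field is finitely generated of transcendence degree $m$ over the perfect field $\bar k$, so $\Omega^1_{\bar F}$ has dimension $m$. Hence any elements of $\cO_F$ whose reductions have independent differentials can be completed to a system of coordinates. Coordinates are necessarily units.

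\begin{lemma}\label{lem:coords}
If $w_1,\dots,w_m$ are coordinates on a Gauss field $F$, then $\Omega^1_{\cO_F}$ is free with basis $\dd w_1,\dots,\dd w_m$.
\end{lemma}

\begin{proof}
The $\bar w_i$ form a separating transcendence basis of $\bar F$. So the valuation on $k(w)$ is the Gauss valuation, and $F$ is a finite extension of the henselisation $k(w)^h$ with the same value group and with separable residue extension. The stability theorem (\cite{Kuh} Theorem 1.1) says in this case that the degree of every finite extension of $k(w)^h$ is the product of its ramification index and its residue degree. Thus $F/k(w)^h$ is unramified, and $\cO_F$ is a filtered colimit of \'etale $\cO_k[w]$-algebras.
\end{proof}

We call a form in $\Omega^j_F$ \emph{integral} if it lies in $\Omega^j_{\cO_F}$. It then has a reduction in $\Omega^j_{\bar F}$. The form $\dlog f$ is integral for every $f\in F^*$, because $f$ is a constant times a unit.

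Recall that $\dlog\colon K^M_j(E)\to\Omega^j_E$ carries the norm of a finite separable extension to the trace. Indeed, over a Galois closure both become the sum of the conjugates.

\begin{lemma}\label{lem:trace}
Let $F'/F$ be a finite extension of Gauss fields. Then the trace of an integral form of top degree $m$ on $F'$ is integral.
\end{lemma}

\begin{proof}
Choose coordinates $w$ on $F$ and $w'$ on $F'$, and write
$$\dlog w'_1\wedge\dots\wedge\dlog w'_m=\delta\,\dd w_1\wedge\dots\wedge\dd w_m .$$
We must show that $\Tr(f\delta)\in\cO_F$ for all $f\in\cO_{F'}$. Give $F(\epsilon)$ the Gauss valuation. The derivations $\partial/\partial w_i$ and $\partial/\partial\epsilon$ preserve $\cO_F[\epsilon]$, so all logarithmic derivatives in $F(\epsilon)$ have absolute value at most $1$. Now apply $\dlog$ to the norm from $F'(\epsilon)$ of the symbol $\{1+\epsilon f,w'_1,\dots,w'_m\}$. We find that
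$$\Tr\frac{f\delta}{1+\epsilon f}=\frac{Q(\epsilon)}{N(1+\epsilon f)},\qquad Q\in F[\epsilon],$$
has absolute value at most $1$. The denominator lies in $\cO_F[\epsilon]$ and has constant term $1$. Hence $Q\in\cO_F[\epsilon]$, and $\Tr(f\delta)=Q(0)$ is integral.
\end{proof}

Suppose now that $F$ is a Gauss field with coordinates $a,b,z_1,\dots,z_n$, and put $\dd z=\dd z_1\wedge\dots\wedge\dd z_n$. For $\sigma\in K_2(F)$, let $\lambda(\sigma)\in\bar F$ be the reduction of
$$\frac{\dlog\sigma\wedge\dd z}{\dlog a\wedge\dlog b\wedge\dd z}\in\cO_F .$$
This is additive and kills $pK_2(F)$. By the theorem of Merkurjev and Suslin \cite{MS}, the map taking $\{u,f\}$ to the class of the symbol algebra $(u,f)_p$ is an isomorphism $K_2(F)/p\to\Br(F)[p]$. It carries norms to corestrictions. We may therefore regard $\lambda$ as a homomorphism
\begin{equation}\label{eq:lambda}
\lambda\colon\Br(F)[p]\to\bar F,\qquad \lambda\bigl((a,b)_p\bigr)=1 .
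\end{equation}

\begin{proposition}\label{prop:vanish}
Let $F'/F$ be finite, let $u\in\cO_{F'}^*$ and let $f\in F'^*$. If $\dd\bar u,\dd\bar z_1,\dots,\dd\bar z_n$ are linearly dependent in $\Omega^1_{\bar F'}$, then
$$\lambda\bigl(\cor_{F'/F}(u,f)_p\bigr)=0 .$$
\end{proposition}

\begin{proof}
The form $\dlog u\wedge\dlog f\wedge\dd z$ on $F'$ is integral and its reduction is zero. So it equals $t\theta$, where $\theta$ is integral and $t\in k$ has $|t|<1$. Then
$$\dlog N_{F'/F}\{u,f\}\wedge\dd z=t\,\Tr\theta,$$
which has reduction zero by Lemma~\ref{lem:trace}.
\end{proof}

\section{The generic norm}\label{sec:generic}

In this section we construct a Gauss field $F$ and a point $y\in J(F)$ which is a sum of norms from splitting fields of $(a,b)_p$, and is as general as such a sum can be. We then show that it is very hard for $y$ to be the norm from a single cyclic extension.

We need the following facts about the reduction of $J$. Let $\cJ$ be the identity component of the Picard scheme of the stable model of $C$ over $\cO_k$. It is a smooth quasi-projective group scheme with generic fibre $J$, and its special fibre $\bar\cJ$ is a semi-abelian variety (\cite{BLR} Section 9.4). By Raynaud's uniformisation (\cite{BL84}, \cite{BL91}), there are an integer $t\geq 0$ and a lattice $M\subset|k^*|^t$ such that $J(K)/\cJ(\cO_K)=|K^*|^t/M$ for every complete extension $K$ of $k$. Applying this to the completion of a Gauss field $K$, for which $|K^*|=|k^*|$, we obtain
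\begin{equation}\label{eq:integral}
J(K)=J(k)+\cJ(\cO_K).
\end{equation}
Let $W$ be the free $\cO_k$-module of rank $g$ of invariant $1$-forms on $\cJ$. For $\omega\in W$ the pullback $\xi^*\omega$ is additive in the point $\xi$ and vanishes for $\xi\in J(k)$. In particular,
\begin{equation}\label{eq:tracepull}
(N_{E'/E}\,\xi)^*\omega=\Tr_{E'/E}(\xi^*\omega).
\end{equation}

Let $\cO_0$ be the Gauss valuation ring of $k(a,b)$ and $\kappa_0$ its residue field. Choose $p$th roots $\alpha$ of $a$ and $\beta$ of $b$, and put
$$v_j=\alpha^j\beta\quad(0\leq j<p),\qquad v_p=\alpha .$$
Consider the product of Weil restrictions
$$\cR=\prod_{j=0}^{p}R_{\cO_0[v_j]/\cO_0}(\cJ).$$
It is smooth over $\cO_0$ with geometrically irreducible fibres (\cite{BLR} Section 7.6). Choose \'etale coordinates $z_1,\dots,z_n$ over $\cO_0$ at the generic point of the special fibre. The local ring at this point is then essentially \'etale over the Gauss valuation ring of $k(a,b,z)$. So its henselisation is the valuation ring of a Gauss field $F$ with coordinates $a,b,z_1,\dots,z_n$. We keep this field and these coordinates for the rest of the section.

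Put $F_j=F(v_j)$. There are tautological points $L_j\in\cJ(\cO_{F_j})$, and we define
\begin{equation}\label{eq:y}
y=\sum_{j=0}^pN_{F_j/F}\,L_j\in\cJ(\cO_F).
\end{equation}
The generic fibre of $\cR$ is geometrically a power of $J$, on which $y$ is the sum of the coordinates. Hence $y\colon\Spec F\to J$ is dominant.

The field $D=\bar F(\bar\alpha,\bar\beta)$ is purely inseparable of degree $p^2$ over $\bar F$ and contains every $\bar F_j$. Let $\ell=\sum\bar L_j\in\bar\cJ(D)$, so that $\bar y=p\ell$. We write $\partial_i$ for the derivation $\partial/\partial z_i$ of $\cO_F$, extended so as to kill $\alpha$ and $\beta$, and also for its reduction.

\begin{lemma}\label{lem:generic}
The point $\ell$ has the following properties.
\begin{enumerate}
\item[(i)] The vectors $\partial_i\ell$ span $\Lie(\bar\cJ)\otimes_{\bar k}D$ as a vector space over $\bar F$.
\item[(ii)] The field generated by $\ell$ over $\bar F$ is $D$.
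\end{enumerate}
\end{lemma}

\begin{proof}
The $\partial_i$ are a basis of the tangent space of $\bar\cR$ at its generic point, which is $\bigoplus_j\Lie(\bar\cJ)\otimes\bar F_j$. Every monomial in $\bar\alpha$ and $\bar\beta$ lies in some $\bar F_j$, so the $\bar F_j$ span $D$. This proves (i).

By (i), the point $\ell$ is a generic point of the Weil restriction of $\bar\cJ$ from $\kappa_0(\bar\alpha,\bar\beta)$ to $\kappa_0$. Over an algebraically closed field $\kappa\supset\kappa_0$, this Weil restriction parametrises the maps
$$\Spec\kappa[\epsilon_1,\epsilon_2]/(\epsilon_1^p,\epsilon_2^p)\to\bar\cJ_\kappa .$$
The closed immersions form an open set, which is not empty because $g\geq 2$. So $\ell\colon\Spec D\to\bar\cJ_{\bar F}$ is a closed immersion, which is (ii).
\end{proof}

We can now prove the result on which the paper turns.

\begin{proposition}\label{prop:key}
Suppose that $g\geq 2p+2$ and let $q\geq p$ be a power of $p$. Let $F'/F$ be finite and let $u\in\cO_{F'}^*$ be such that $\dd\bar u,\dd\bar z_1,\dots,\dd\bar z_n$ are linearly independent in $\Omega^1_{\bar F'}$. Then $(q/p)y$ is not a norm from $K=F'(u^{1/q})$ to $F'$.
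\end{proposition}

\begin{proof}
The idea is that a norm from $K$ pulls back $g-2$ independent invariant forms to multiples of $q$, and that on dividing by $q$ and reducing we obtain $g-2$ independent vectors in a space of dimension at most $2p-1$.

Complete $u,z_1,\dots,z_n$ to coordinates $u,z,w$ on $F'$. Let $\nu=u^{1/p}$ and $K_1=F'(\nu)\subseteq K$. Since $\bar u$ is not a $p$th power, $K/F'$ is cyclic of degree $q$, with $\cO_K=\cO_{F'}[u^{1/q}]$ and with purely inseparable residue extension. Moreover $u^{1/q},z,w$ are coordinates on $K$. Let $\pi\colon\cO_K\to\cO_{F'}$ be the coefficient of $1$ with respect to the basis $u^{i/q}$, $0\leq i<q$. Apply $\pi$ to $1$-forms coefficient by coefficient in the basis $\dlog u^{1/q},\dd z_i,\dd w$. This basis is Galois invariant, so $\Tr_{K/F'}=q\pi$ on $1$-forms. In the same way $\Tr_{K_1/F'}=p\pi$, using the basis $\dlog\nu,\dd z_i,\dd w$. We also write $\pi$ for the reductions of these maps.

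Suppose that $(q/p)y=N_{K/F'}\,\xi_0$. By (\ref{eq:integral}), we have $\xi_0=\gamma+\xi$ with $\gamma\in J(k)$ and $\xi\in\cJ(\cO_K)$. Then $q\gamma=(q/p)y-N_{K/F'}\,\xi$ is integral, and reducing this equation gives
$$q(\ell-\bar\xi)=\overline{q\gamma}\in\bar\cJ(\bar k).$$
Multiplication by $q$ on a semi-abelian variety has finite fibres, so $\ell-\bar\xi\in\bar\cJ(\bar k)$. By Lemma~\ref{lem:generic}(ii), it follows that $D\subseteq\bar K$, and that $\ell$ and $\bar\xi$ pull back each invariant form to the same element of $\Omega^1_{\bar K}$. An element of $\bar K=\bar F'(\bar u^{1/q})$ whose $p$th power lies in $\bar F'$ belongs to $\bar F'(\bar\nu)$. So in fact $D\subseteq\bar K_1$.

Next we compute $y^*\omega$, extending all pullbacks linearly to $\omega\in W\otimes\cO_F$. Let $V\subseteq W\otimes\cO_F$ consist of those $\omega$ for which $y^*\omega$ has no terms in $\dd a$ or $\dd b$. It is the kernel of a map to $\cO_F^2$. A finitely generated torsion-free module over a valuation ring is free, so $V$ is a direct summand of rank at least $g-2$. By (\ref{eq:tracepull}), the coefficient of $\dd z_i$ in $y^*\omega$ is $\sum_j\Tr_{F_j/F}\,\omega(\partial_iL_j)$, and the trace from $F_j$ is $p$ times the coefficient of $1$ in the basis of powers of $v_j$. Hence, for $\omega\in V$,
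\begin{equation}\label{eq:yomega}
y^*\omega=p\sum_it_i\,\dd z_i,\qquad t_i\in\cO_F,\qquad \bar t_i=\tau\bigl(\bar\omega(\partial_i\ell)\bigr),
\end{equation}
where $\tau\colon D\to\bar F$ is the coefficient of $1$ in the basis $\bar\alpha^i\bar\beta^j$, $0\leq i,j<p$.

We claim that, for $\omega\in V$,
\begin{equation}\label{eq:claim}
\pi(\ell^*\bar\omega)=\sum_i\bar t_i\,\dd\bar z_i\quad\text{in }\Omega^1_{\bar K_1}.
\end{equation}
Indeed, (\ref{eq:tracepull}) gives $(q/p)\,y^*\omega=q\,\pi(\xi^*\omega)$. Dividing by $q$, we get $\pi(\xi^*\omega)=\sum t_i\,\dd z_i$. Now reduce, and note that the map $\Omega^1_{\bar K_1}\to\Omega^1_{\bar K}$ does not change the coefficients of $\dd\bar z_i$ and $\dd\bar w$. This shows that the two sides of (\ref{eq:claim}) differ only by a term $s\dlog\bar\nu$ with $s\in\bar F'$. To see that $s=0$, lift $\ell$ to a point $L\in\cJ(\cO_{K_1})$, which is possible because $\cJ$ is smooth and $\cO_{K_1}$ is henselian. The norm $N_{K_1/F'}L$ has reduction $p\ell=\bar y$. So by (\ref{eq:yomega}) it pulls $\omega$ back to a form whose reduction in $\Omega^1_{\bar F'}$ is zero. But this form is $p\,\pi(L^*\omega)$, and since $p\dlog\nu=\dlog u$ its reduction is $s\dlog\bar u$. Thus $s=0$ and the claim is proved.

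The forms $\dd\bar\alpha,\dd\bar\beta,\dd\bar z_i$ are a basis of $\Omega^1_D$, so
$$\ell^*\bar\omega=\sum_i\bar\omega(\partial_i\ell)\,\dd\bar z_i+f_1\,\dd\bar\alpha+f_2\,\dd\bar\beta$$
for some $f_1,f_2\in D$. Consider the $\bar F$-linear map $\phi=\tau-\pi|_D\colon D\to\bar F'$. Substituting in (\ref{eq:claim}), we obtain
\begin{equation}\label{eq:main}
\sum_i\phi\bigl(\bar\omega(\partial_i\ell)\bigr)\,\dd\bar z_i=\pi(f_1\,\dd\bar\alpha+f_2\,\dd\bar\beta)\qquad(\omega\in V).
\end{equation}
We finish by comparing the dimensions over $\bar F'$ of the spaces spanned by the two sides.

First, $\phi\neq 0$. For the bilinear form $\tau(ff')$ on $D$ has rank $p^2$, whereas the form $\pi(ff')$ is pulled back from $\bar K_1$, which has dimension $p$ over $\bar F'$, and so has a Gram matrix of rank at most $p$. Now let $\omega_1,\dots,\omega_g$ be a basis of $W$. If $c_1,\dots,c_g\in\bar F'$ satisfy $\sum_lc_l\,\phi(\bar\omega_l(\partial_i\ell))=0$ for all $i$, then Lemma~\ref{lem:generic}(i) gives $c_l\,\phi(D)=0$, and so $c_l=0$, for every $l$. Thus the left side of (\ref{eq:main}) defines an injective $\bar F'$-linear map on $W\otimes\bar F'$. As $\omega$ runs over $V$, its values span a space of dimension at least $g-2$.

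On the other hand, the right side lies in
$$S=\pi\bigl(\bar K_1\,\dd\bar\alpha+\bar K_1\,\dd\bar\beta\bigr),$$
which has dimension at most $2p$. More precisely, it lies in the subspace $S_0\subseteq S$ of forms with no term in $\dlog\bar\nu$. If $\dd\bar\alpha$ or $\dd\bar\beta$ has a non-zero coefficient of $\dlog\bar\nu$, then dividing by that coefficient and applying $\pi$ shows that $S_0\neq S$. If neither does, then $\partial/\partial\bar\nu$ kills $\bar\alpha$ and $\bar\beta$, so both lie in $\bar F'$ and $\dim S\leq 2$. In either case $\dim S_0\leq 2p-1$. Hence $g-2\leq 2p-1$, contrary to our hypothesis.
\end{proof}

\section{Construction of the zero-cycle}\label{sec:cycle}

Let $p$ be a prime dividing $h$, and let $q$ be the largest power of $p$ which divides $h$. Then $\psi_p=(h/p)\psi$ is killed by $p$. We take the field $F$ and the point $y$ of section~\ref{sec:generic}, and the homomorphism $\lambda$ of (\ref{eq:lambda}).

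\begin{theorem}\label{thm:main}
Suppose that $g\geq 2p+2$. Let $x=(q/p)y$, let $X=X_x$ and let $\Xc$ be a smooth projective compactification of $X$ over $F$. Then there is a homomorphism $\Lambda\colon\CH_0(\Xc)\to\bar F$ such that
\begin{equation}\label{eq:Lambda}
\Lambda(e)=\lambda\bigl(\cor_{F(e)/F}\psi_p(e)\bigr)
\end{equation}
for every closed point $e$ of $X$. Moreover, there are points $e_0,e_1\in X(F)$ with $\Lambda(e_1-e_0)\neq 0$.
\end{theorem}

\begin{proof}
We use Chow's moving lemma in the following form (\cite{Blo}, \cite{KL}). The group $\CH_0(\Xc)$ is generated by the closed points of $X$. The relations are generated by the cycles $e_*\operatorname{div}(f)$, where $e\colon\Gamma\to\Xc$ is a map from a smooth connected projective curve whose image meets $X$, and $f\in F(\Gamma)^*$ has all its zeros and poles in $e^{-1}(X)$. So we must check that (\ref{eq:Lambda}) vanishes on such a cycle.

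Let $B=e^*\psi_p\in H^2(F(\Gamma),\ZZ/p)$. The reciprocity law on $\Gamma$ says that the corestrictions to $F$ of the residues of $(f)\cup B$ add up to zero. At each closed point $P$, either $B$ is unramified or $f$ is a unit. Therefore
\begin{equation}\label{eq:recip}
\sum_P\operatorname{ord}_P(f)\,\cor_{F(P)/F}B(P)=\pm\sum_P\cor_{F(P)/F}\bigl(\partial_PB\cup(f(P))\bigr),
\end{equation}
where the second sum is over the points at which $\partial_PB\neq 0$.

Let $P$ be such a point and put $F'=F(P)$. The residue $\chi$ of $e^*\psi$ at $P$ satisfies $h\chi=0$ and $(h/p)\chi\neq 0$, so its order is divisible by $q$. Let $K/F'$ be the subextension of degree $q$ of the cyclic extension defined by $\chi$. Since $F'^*=k^*\cO_{F'}^*$, we may write $K=F'(u^{1/q})$ with $u$ a unit, and then $\partial_PB$ is a multiple of $(u)$. By Proposition~\ref{prop:residue}, $x$ is a norm from $K$. So, by Proposition~\ref{prop:key}, the forms $\dd\bar u,\dd\bar z_1,\dots,\dd\bar z_n$ are dependent. By Proposition~\ref{prop:vanish}, $\lambda$ kills the term of (\ref{eq:recip}) coming from $P$. Thus $\lambda$ kills the left side of (\ref{eq:recip}), and $\Lambda$ is well defined.

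By Lemma~\ref{lem:killed} below, there is a point $e_0\in X(F)$ with $\psi(e_0)=0$. To find $e_1$, let $A$ be the class of the symbol algebra $(a,b)_q$. It is split by each of the fields $K_j=F(v_j^{p/q})$, which are obtained by taking a $q$th root of $a^jb$ or of $a$. The field $K_j$ has degree $q$ over $F$ and degree $q/p$ over $F_j$, so (\ref{eq:y}) gives
$$x=\sum_jN_{K_j/F}\,L_j .$$
By Lemma~\ref{lem:exist} below, there is a point $e_1\in X(F)$ with $\psi(e_1)=A$. Then $\psi_p(e_1)=(h/q)\,(a,b)_p$, and so $\Lambda(e_1-e_0)=h/q$, which is not zero in $\bar F$.
\end{proof}

Granting the two lemmas, we can deduce the theorems of the introduction. The first assertion of Theorem~\ref{thm:3} is part of Lemma~\ref{lem:killed}. The point $x\colon\Spec F\to J$ is dominant because $y$ is, so $X$ is obtained from the generic fibre of $\det$ by extension of scalars. The cycle $e_1-e_0$ has finite order and has non-zero image in a vector space over $\mathbb{F}_p$, so some multiple of it has order $p$. Finally, $A_0$ is a stable birational invariant of smooth projective varieties over any field (cf.\ \cite{Ful} Example 16.1.11), and it vanishes over every extension field for a retract rational variety (\cite{CTP} Lemme 1.5). This proves Theorem~\ref{thm:3}.

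For Theorem~\ref{thm:1}, suppose that $\moduli{r}{d}\times\PP^s$ is birational to $\moduli{r'}{d'}\times\PP^{s'}$. The fibres of both varieties over $J$ are unirational, by Lemma~\ref{lem:killed}, and $J$ contains no rational curves. Hence the birational map covers a birational automorphism of $J$. So, after the two ground fields are identified by this automorphism, the generic fibres of the two determinant maps are stably birational. By Theorem~\ref{thm:3}, there is a field over which $A_0$ of the first has an element of order $p$, while $A_0$ of the second is killed by $\hcf(r',d')$. Thus $p$ divides $\hcf(r',d')$. The statement about $J$ is the case $r'=1$. Theorem~\ref{thm:2} follows, since any prime dividing $h$ is at most $r$.

It remains to prove the lemmas. The first rests on the classical description of bundles as extensions.

\begin{lemma}\label{lem:killed}
Let $F$ be any field containing $k$, let $x\in J(F)$ and let $\Xc$ be a smooth projective compactification of $X_x$. Then $X_x$ is unirational over $F$, it has a point $e_0\in X_x(F)$ with $\psi(e_0)=0$, and $hA_0(\Xc)=0$.
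\end{lemma}

\begin{proof}
Since $C$ has a rational point, $x$ is represented by a line bundle $L$ of degree $d$ on $C_F$. Let $\cE$ be a bundle of rank $r$ and determinant $L$, defined over an extension $E$ of $F$. For large $m$ the bundle $\cE(mc)$ is generated by its sections, and $r-1$ general sections give an exact sequence
$$0\to\cO^{r-1}\to\cE(mc)\to L(rmc)\to 0 .$$
One value of $m$ serves for all stable bundles. The extensions with stable middle term therefore form a non-empty open subset $U$ of an affine space over $F$. There is a map $U\to X_x$ along which $\psi$ pulls back to zero, and every $E$-point of $X_x$ at which $\psi$ vanishes lifts to $U(E)$. This gives the unirationality and the point $e_0$. It also shows that any two $E$-points at which $\psi$ vanishes are rationally equivalent on $\Xc_E$.

Now let $e$ be a closed point of $X_x$. By Lemma~\ref{lem:det}(i), the class $\psi(e)$ has a splitting field $E$ whose degree $i$ over $F(e)$ divides $h$. Over $E$ the points $e$ and $e_0$ are rationally equivalent, and pushing forward to $\Xc$ gives $i\bigl(e-\deg(e)\,e_0\bigr)=0$. The cycles $e-\deg(e)\,e_0$ generate $A_0(\Xc)$.
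\end{proof}

The second lemma is a converse to Lemma~\ref{lem:det}(ii), and is proved by Hecke modification of a trivial twisted bundle.

\begin{lemma}\label{lem:exist}
Let $F$ be a Gauss field and let $A\in\Br(F)$ be split by extensions $K_0,\dots,K_s$, each of degree $q$, where $q$ divides $h$. If $x=\sum_jN_{K_j/F}\,L_j$ with $L_j\in J(K_j)$, then there is a point $e\in X_x(F)$ with $\psi(e)=A$.
\end{lemma}

\begin{proof}
Let $T$ be an $A$-twisted vector space of dimension $r$, and let $\PP(T)$ be the Severi--Brauer variety of its one-dimensional quotients. Take $m$ large and put $N=rm-d$, which is a multiple of $q$. Let $Y$ be the $F$-variety of reduced finite subschemes $Z\subset C\times\PP(T)$ which project isomorphically onto a member of the linear system $|Nc-x|$. \'Etale locally over the open set of reduced members, $Y$ is a product with $(\PP^{r-1})^N$. So it is smooth and geometrically irreducible.

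A point $Z$ of $Y$ defines a quotient of $T\otimes\cO(mc)$ of length $N$, whose kernel $\cE_Z$ is an $A$-twisted bundle of rank $r$, degree $d$ and determinant $x$. The open set $Y^s\subseteq Y$ on which $\cE_Z$ is stable is not empty. Indeed, let $\cE$ be a stable bundle of determinant $x$ over an algebraic closure of $F$. For large $m$, the bundle $\cE^\vee(mc)$ is generated by its sections, so $r$ general sections degenerate along a reduced divisor, and dualising exhibits $\cE$ as some $\cE_Z$. We thus have a map $Y^s\to X_x$ which pulls $\psi$ back to $A$, and it is enough to find an $F$-point of $Y^s$.

Write $N/q=\sum_jN_j$ with every $N_j\geq 2g$. Choose a divisor $\Delta_j\in|N_jc-L_j|$ defined over $K_j$ and a point $P_j\in\PP(T)(K_j)$. The divisor $\Delta=\sum_jN_{K_j/F}\,\Delta_j$ belongs to $|Nc-x|$. The tuples $(\Delta_j)$ are the $F$-points of a product of Weil restrictions of projective spaces, in which they are Zariski dense. Since the linear systems have no base points, we may therefore choose them so that $\Delta$ is reduced. The union of the conjugates of the subschemes $\Delta_j\times P_j$ is then an $F$-point of $Y$. As $F$ is henselian and $Y$ is smooth and irreducible, the implicit function theorem shows that $Y(F)$ is Zariski dense in $Y$. Hence it meets $Y^s$.
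\end{proof}

\begin{thebibliography}{BL91}

\bibitem[BPT]{BPT} P. Belmans, G. Petrella and S. Torres, \emph{Brauer groups of resolved quiver moduli via gerbes}, arXiv:2607.06164.

\bibitem[BHH]{BHH} I. Biswas, A. Hogadi and Y. I. Holla, \emph{The Brauer group of desingularization of moduli spaces of vector bundles over a curve}, Cent. Eur. J. Math. 10 (2012).

\bibitem[Blo]{Blo} S. Bloch, \emph{Algebraic cycles and higher $K$-theory}, Adv. Math. 61 (1986).

\bibitem[BE]{BE} S. Bloch and H. Esnault, \emph{The coniveau filtration and non-divisibility for algebraic cycles}, Math. Ann. 304 (1996).

\bibitem[BK]{BK} S. Bloch and K. Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES 63 (1986).

\bibitem[BL84]{BL84} S. Bosch and W. L\"utkebohmert, \emph{Stable reduction and uniformization of abelian varieties II}, Invent. Math. 78 (1984).

\bibitem[BL91]{BL91} S. Bosch and W. L\"utkebohmert, \emph{Degenerating abelian varieties}, Topology 30 (1991).

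\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[CTO]{CTO} J.-L. Colliot-Th\'el\`ene and M. Ojanguren, \emph{Vari\'et\'es unirationnelles non rationnelles: au-del\`a de l'exemple d'Artin et Mumford}, Invent. Math. 97 (1989).

\bibitem[CTP]{CTP} J.-L. Colliot-Th\'el\`ene and A. Pirutka, \emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[FL]{FL} E. Fiammengo and M. L\"uders, \emph{Stably $\mathbb{A}^1$-connected varieties that are not $\mathbb{A}^1$-connected}, arXiv:2612.25123.

\bibitem[Ful]{Ful} W. Fulton, \emph{Intersection theory}, second edition, Springer, 1998.

\bibitem[GS]{GS} P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge University Press, 2006.

\bibitem[Hof]{Hof} N. Hoffmann, \emph{Rationality and Poincar\'e families for vector bundles with extra structure on a curve}, Int. Math. Res. Not. (2007), rnm010.

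\bibitem[KS]{KS} A. King and A. Schofield, \emph{Rationality of moduli of vector bundles on curves}, Indag. Math. 10 (1999).

\bibitem[Kol]{Kol} J. Koll\'ar, \emph{Nonrational hypersurfaces}, J. Amer. Math. Soc. 8 (1995).

\bibitem[KL]{KL} A. Krishna and M. Levine, \emph{Additive higher Chow groups of schemes}, J. Reine Angew. Math. 619 (2008).

\bibitem[Kuh]{Kuh} F.-V. Kuhlmann, \emph{Elimination of ramification I: the generalized stability theorem}, Trans. Amer. Math. Soc. 362 (2010).

\bibitem[MS]{MS} A. S. Merkurjev and A. A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).

\bibitem[NR]{NR} M. S. Narasimhan and S. Ramanan, \emph{Moduli of vector bundles on a compact Riemann surface}, Ann. of Math. 89 (1969).

\bibitem[New]{New} P. E. Newstead, \emph{Rationality of moduli spaces of stable bundles}, Math. Ann. 215 (1975); correction, ibid. 249 (1980).

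\bibitem[Nit]{Nit} N. Nitsure, \emph{Cohomology of desingularization of moduli space of vector bundles}, Compositio Math. 69 (1989).

\bibitem[Tot]{Tot} B. Totaro, \emph{Hypersurfaces that are not stably rational}, J. Amer. Math. Soc. 29 (2016).

\end{thebibliography}
\end{document}
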